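\documentclass[10pt,a4paper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Hash}{\mathrm{Hash}}

\begin{document}
\title{Systematic $k$-Deletion Correcting Codes\\ Below the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many bits must be appended to an arbitrary $n$-bit message so that it can be recovered after $k$ deletions? For fixed $k$, Levenshtein's arguments place the answer between $k\log n$ and $2k\log n$, up to lower order terms. We reduce the upper bound by a constant factor: $\frac{7k+3}{4}\log n+O(k\log(k\log n))$ bits suffice, for all $n$ and $k$. The same bound holds for deterministic one-way document exchange under $k$ insertions and deletions, with no assumption on the document. The proof shows existence and does not give efficient algorithms.
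\end{abstract}

\section{Introduction}
Let $d(x,y)$ be the least number of insertions and deletions that turn a binary string $x$ into a binary string $y$. Distinct $x,y\in\{0,1\}^n$ are \emph{confusable} if $d(x,y)\le 2k$, that is, if they have a common subsequence of length $n-k$. A \emph{$k$-deletion code} is a set without confusable pairs. Levenshtein~\cite{lev} showed that for fixed $k$ the least redundancy of such a code lies between $k\log n-O(1)$ and $2k\log n+O(1)$. The upper bound is the greedy, or Gilbert--Varshamov, bound. For $k=1$ the Varshamov--Tenengolts code~\cite{vt} meets the lower bound.

A code is \emph{systematic} if each codeword consists of the message followed by check bits. Up to lower order terms, this amounts to finding a short hash that takes different values on confusable strings. Such a hash also solves \emph{deterministic document exchange}, where a sender who holds $x$ sends one message to a receiver who holds an edited copy of $x$~\cite{wit,orl}. An ordinary code may leave out any inconvenient strings, but the hash has to handle all of them. Greedy coloring gives a hash of $2k\log n+O(1)$ bits.

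Much work has gone into reaching the greedy bound efficiently. After Brakensiek, Guruswami and Zbarsky~\cite{bgz}, redundancy $O(k\log n)$ was obtained by Cheng, Jin, Li and Wu~\cite{cjlw} and by Sima and Bruck~\cite{sb}; see also~\cite{hae}. The code in~\cite{sb} has redundancy $8k\log n+o(\log n)$, and that paper asks for systematic codes of optimal redundancy. Systematic codes with leading coefficients $4k$ and $4k-1$ followed in~\cite{sgb,spch}. The coefficient $2k$ was reached explicitly for $k=2$ in~\cite{gh}, and recently for every fixed $k$ in~\cite{bwhv,xc,gsy}.

Less is known below the greedy bound. Alon, Bourla, Graham, He and Kravitz~\cite{abghk} saved an additive $\log\log n$. En Gad~\cite{eg} proved that codes with redundancy $(2k-1)\log n+O_k(\log\log n)$ exist for $k\ge2$. His codes use only strings without long repeats and discard further strings, so they are not systematic. Neither result lowers the cost of $2\log n$ bits per deletion when $k$ is large.

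We lower this cost to $\frac74\log n$, and we do so for every message. Logarithms are to base $2$, and all implied constants below are absolute.

\begin{theorem}\label{thm:main}
Let $n\ge4$ and $1\le k<n$. There is a function $\Hash:\{0,1\}^n\to\{0,1\}^\ell$ with
\[
\ell\le \frac{7k+3}{4}\log n+O\big(k\log(k\log n)\big)
\]
such that every $x\in\{0,1\}^n$ is determined by $\Hash(x)$ together with any string $z$ satisfying $d(x,z)\le k$. Moreover, there is a systematic $k$-deletion code for $n$-bit messages whose redundancy obeys the same bound.
\end{theorem}

The proof also gives large codes under an arbitrary constraint on the codewords.

\begin{theorem}\label{thm:subset}
Let $n\ge4$ and $1\le k<n$. Every set $\cS\subseteq\{0,1\}^n$ contains a $k$-deletion code of size at least $|\cS|\,n^{-7k/4}(k\log n)^{-O(k)}$.
\end{theorem}

The error term in Theorem~\ref{thm:main} is $o(k\log n)$ whenever $k=n^{o(1)}$. The coefficient $(7k+3)/4$ is below $2k$ for $k\ge4$. For $k\ge8$ it is also below $2k-1$, the best published coefficient for codes that need not be systematic. We do not close the gap to the lower bound $k\log n$, and our hash is not explicit.

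The proof has three ingredients: (i) \emph{parity checks relative to a center}, (ii) \emph{a choice among four ways of removing a conflict}, and (iii) \emph{a measure of distance that contracts periodic stretches}. We first describe them informally.

Sima and Bruck~\cite{sb} use algebraic checks on vectors whose ones are far apart. We apply a similar principle to a different sparse object. We describe $x$ by a \emph{center} $c$ and a list of edits, far apart from each other, that turn $c$ into $x$. For a typical $x$ the list has about $n^{3/4}$ entries. Among strings with the same center, insertions and deletions act on the list like Hamming errors, so a BCH syndrome of about $k\log n$ bits separates them. The center and the syndrome together form a \emph{key}. Each string has many keys, and we switch keys on at random, as in correlated sampling~\cite{bro,hol} and random padded decompositions~\cite{ckr}.

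It remains to remove conflicts between strings $x$ and $y$ with different keys. A center of $y$ is usually also a center of $x$, with $2k$ more edits on the list. These edits cannot be told apart from the $n^{3/4}$ others, so each multiplies the number of competing centers by only $n^{1/4}$, and not by $n$. Counting keys is then much cheaper than counting strings. The saving is lost for a difference between $x$ and $y$ that lies next to an edit on the list, but such differences are rare, and then it pays to count strings. We may discard either $x$ or $y$, and we may count either keys or strings. The product of the four resulting costs is at most $n^{7k}$, so one of them is at most $n^{7k/4}$.

Periodic stretches are the obstacle to handling all messages. Inside one, edits interact at any distance. We therefore treat a whole stretch as one location, in the spirit of string synchronizing sets~\cite{kk}. An edit deep inside a stretch is then harder to hide in the list, but its inverse is rarer by the same factor. The two effects cancel in the product of the four costs.

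We now give the definitions. Put
\[
P=8k,\qquad L=2P+1,\qquad D=16kL,\qquad p=n^{-1/4}.
\]
A \emph{window} is a substring of length $L$. It is \emph{aperiodic} if it has no period in $\{1,\dots,P\}$. The \emph{positions} of a string $x$ are $1,\dots,|x|+1$. Position $i$ is a \emph{break} if $i<L$, or $i=|x|+1$, or the window $x[i-L+1..i]$ is aperiodic. Let $\beta_x(i)$ be the number of breaks in $[1,i]$. The \emph{gap} between two positions and the \emph{depth} of a position are
\[
\Delta_x(i,j)=|\beta_x(i)-\beta_x(j)|,\qquad
\rho_x(i)=1+i-\max\{b\le i: b\text{ is a break of }x\}.
\]

An \emph{operation} at position $i$ deletes $x_i$ or inserts a bit just before $x_i$ (at the end, if $i=|x|+1$). It is an \emph{edit} if the longest common prefix of $x$ and the result has length $i-1$. So a deletion is an edit when $x_i\ne x_{i+1}$ or $i=|x|$, and an insertion is an edit when the new bit differs from $x_i$ or $i=|x|+1$. There are at most two edits at each position, and every string at distance $1$ from $x$ comes from exactly one edit. For a set $E$ of operations at distinct positions, $x+E$ is the result of applying them simultaneously. A \emph{pattern} of $x$ is a set $E$ of edits, possibly empty, whose positions have pairwise gaps at least $D$. Its \emph{center} is $x+E$.

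Section~\ref{sec:outline} states the main lemmas and the known results that we use. Section~\ref{sec:keys} treats strings with a common center. Section~\ref{sec:transfer} compares the patterns of nearby strings, and Section~\ref{sec:count} counts conflicts. Section~\ref{sec:random} builds a random code, from which Section~\ref{sec:encoding} derives both theorems. Section~\ref{sec:conclusion} lists open problems.

\section{Outline and Preliminaries}\label{sec:outline}
Set
\[
M=k\log n,\qquad \lambda=2\big(1+\ln(2n+1)\big),\qquad K=4D\lambda .
\]
Note that $K=M^{O(1)}$. Until Section~\ref{sec:encoding} we assume that
\begin{equation}\label{eq:assume}
2kKp\le1 .
\end{equation}
When this fails, both theorems will follow from the greedy bound.

We first define keys. Let $Q$ be the power of two with $4n+4<Q\le 8n+8$. A center $c$ of a string in $\{0,1\}^n$ has length at most $2n+1$, so at most $4n+4$ strings lie at distance $1$ from it. For each $c$, fix an injection $\alpha_c$ from these strings into $\mathbb F_Q\setminus\{0\}$. For a set $F$ of operations on $c$, let $\Lambda(F)=\{c+\{f\}:f\in F\}$. Given a pattern $E$ of $x\in\{0,1\}^n$ with center $c$, let $E^{-1}$ be the set of operations on $c$ that undo the edits of $E$. Thus $x=c+E^{-1}$. The \emph{key} of $(x,E)$ is
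\[
\kappa(x,E)=\bigg(c,\ \Big(\sum_{z\in\Lambda(E^{-1})}\alpha_c(z)^j\Big)_{j=1,3,\dots,2k-1}\bigg).
\]
Each center occurs in at most $Q^k$ keys. The first lemma is proved in Section~\ref{sec:keys}.

\begin{lemma}\label{lem:keys}
Let $x\in\{0,1\}^n$.
\begin{enumerate}
\item[(a)] Distinct patterns of $x$ have distinct keys.
\item[(b)] If $y$ is confusable with $x$, then $\kappa(x,E)\ne\kappa(y,E')$ for all patterns $E$ of $x$ and $E'$ of $y$.
\end{enumerate}
\end{lemma}

Next we put a probability distribution on the patterns of a string $x$. An edit $e$ at position $i$ has \emph{weight} $w_x(e)=p/\rho_x(i)$. Define
\[
w_x(E)=\prod_{e\in E}w_x(e),\qquad Z(x)=\sum_{E\text{ a pattern of }x}w_x(E),\qquad \mu_x(E)=\frac{w_x(E)}{Z(x)} .
\]
A \emph{conflict} is a quadruple $(x,E,y,E')$ in which $x,y\in\{0,1\}^n$ are confusable, $E$ is a pattern of $x$, and $E'$ is a pattern of $y$. Its \emph{reverse} is $(y,E',x,E)$. The next lemma is the core of the paper and is proved in Section~\ref{sec:count}. Inequality~\eqref{eq:strings} counts competing strings, and inequality~\eqref{eq:keys} counts competing keys.

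\begin{lemma}\label{lem:types}
The conflicts can be divided into $M^{O(k)}$ types, some of them called \emph{cheap}, so that the following hold.
\begin{enumerate}
\item[(a)] Every conflict either has a cheap type or has a reverse of cheap type.
\item[(b)] For every $x\in\{0,1\}^n$ and every cheap type $\tau$, at least one of the following inequalities holds:
\begin{align}
\sum_{(E,y,E')}\mu_x(E)\,\mu_y(E')&\le M^{O(k)}n^{7k/4},\label{eq:strings}\\
\sum_{\kappa}\ \max_{(E,y,E'):\ \kappa(y,E')=\kappa}\mu_y(E')&\le M^{O(k)}n^{7k/4}.\label{eq:keys}
\end{align}
Here $(E,y,E')$ ranges over the triples for which $(x,E,y,E')$ is a conflict of type $\tau$, and an empty maximum is $0$.
\end{enumerate}
\end{lemma}

In Section~\ref{sec:random} we combine these lemmas into a random code that gives every string a fair chance of being a codeword. Let $r=\lceil4\lambda p(n+1)\rceil$.

\begin{lemma}\label{lem:random}
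There are a number $\delta\ge n^{-7k/4}M^{-O(k)}$ and a random $k$-deletion code $\cC\subseteq\{0,1\}^n$ with $\Pr[x\in\cC]\ge\delta$ for every $x\in\{0,1\}^n$. The code is a function of independent random variables, one for each key. The event $x\in\cC$ depends only on the variables of keys whose centers are within distance $r+2k$ of $x$.
\end{lemma}

We use three known results: the BCH bound~\cite{ms}, the greedy bound~\cite{lev}, and the Lov\'asz Local Lemma~\cite{as}.

\begin{lemma}\label{lem:bch}
Let $Q$ be a power of two. If $A\subseteq\mathbb F_Q\setminus\{0\}$ and $1\le|A|\le2k$, then $\sum_{a\in A}a^j\ne0$ for some $j\in\{1,3,\dots,2k-1\}$.
\end{lemma}

\begin{lemma}\label{lem:greedy}
For $m\ge1$ and $x\in\{0,1\}^n$, at most $2n^{2m}$ strings $y\in\{0,1\}^n$, including $x$, satisfy $d(x,y)\le2m$. Hence $\{0,1\}^n$ can be partitioned into at most $2n^{2k}$ $k$-deletion codes.
\end{lemma}

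\begin{lemma}\label{lem:lll}
Suppose that each of finitely many events has probability at most $q$ and is mutually independent of all but at most $b-1$ of the others. If $\mathrm{e}\,qb\le1$, then with positive probability none of them occurs.
\end{lemma}

We close this section with some notation. An \emph{alignment} of $x$ and $y$ is a path of pairs $(i,j)$ from $(1,1)$ to $(|x|+1,|y|+1)$. Each step is either a \emph{match}, which increases both coordinates by one and requires $x_i=y_j$, or a \emph{skip}, which increases one coordinate by one. The least possible number of skips is $d(x,y)$. A skip that starts at $(i,j)$ is an operation on $x$ at position $i$: it deletes $x_i$ or inserts $y_j$. An alignment with $t$ skips cuts the matched letters into common substrings $u_0,\dots,u_t$, possibly empty, which we call \emph{stretches}. We often use the standard identity $d(uav,ubv)=d(a,b)$.

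Finally, let $i<j$ be positions of $x$, and let $u$ be $x[i..j-1]$ or $x[i+1..j-1]$. Then
\begin{equation}\label{eq:windows}
\Delta_x(i,j)-L\ \le\ \#\{\text{aperiodic windows in }u\}\ \le\ \Delta_x(i,j).
\end{equation}
Indeed, each such window ends at a break in $(i,j]$, and each break in $[i+L,j-1]$ is the end of such a window. Table~\ref{tab:dep} shows how the statements depend on one another.

\begin{table}[h]
\centering
\caption{Logical structure of the proof.}\label{tab:dep}
\begin{tabular}{ll}
\hline
Statement & Uses\\
\hline
Lemma~\ref{lem:keys} & Propositions~\ref{prop:add} and~\ref{prop:labels}, Lemma~\ref{lem:bch}\\
Lemma~\ref{lem:types} & Propositions~\ref{prop:hit}--\ref{prop:product}\\
Lemma~\ref{lem:random} & Lemmas~\ref{lem:keys} and~\ref{lem:types}\\
Theorems~\ref{thm:main} and~\ref{thm:subset} & Lemmas~\ref{lem:random}, \ref{lem:greedy} and~\ref{lem:lll}\\
\hline
\end{tabular}
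\end{table}

\section{Separating strings with a common center}\label{sec:keys}
This section proves Lemma~\ref{lem:keys}. Proposition~\ref{prop:add} shows that distances add up across aperiodic separators. Proposition~\ref{prop:labels} deduces that, near a fixed center, $d$ is at least a Hamming distance.

\begin{proposition}\label{prop:add}
Let $x=u_0a_1u_1\cdots a_su_s$ and $y=u_0b_1u_1\cdots b_su_s$, where for each $h$ the strings $a_h$ and $b_h$ are distinct and differ in length by at most $2$. Suppose that each of $u_1,\dots,u_{s-1}$ contains $2k+1$ disjoint aperiodic windows. If $d(x,y)\le2k$, then $d(x,y)\ge\sum_h d(a_h,b_h)$.
\end{proposition}
\begin{proof}
Fix an alignment with $d(x,y)$ skips, and let $1\le h\le\min\{s-1,2k+1\}$. The displayed copies of $u_h$ in $x$ and $y$ are displaced by an amount $o_h$ with $|o_h|\le2h\le6k$.

Consider $2k+1$ disjoint aperiodic windows in the copy of $u_h$ in $x$. Each skip interrupts at most one of them. So one of them, say $W$, is matched letter by letter to a substring of $y$, with a displacement $o$ satisfying $|o|\le2k$. The string $y$ then contains $W$ at both displacements $o$ and $o_h$. If $o\ne o_h$, these two occurrences give $W$ the period $|o-o_h|\le P$, which is impossible. Hence the alignment matches a letter of $u_h$ in $x$ to the same letter of $u_h$ in $y$.

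Cut the alignment at one such match for each $h\le\min\{s-1,2k+1\}$. The piece that ends at the $h$-th cut aligns two strings of the form $ua_hv$ and $ub_hv$, so it has at least $d(a_h,b_h)\ge1$ skips. As there are at most $2k$ skips, $s-1\le2k$. So there is a cut in each of $u_1,\dots,u_{s-1}$, and the last piece has at least $d(a_s,b_s)$ skips. Summing over the pieces completes the proof.
\end{proof}

\begin{proposition}\label{prop:labels}
Let $F$ and $F'$ be sets of operations on a string $c$. Suppose that within each set the positions have pairwise gaps at least $D/2$. Let $x=c+F$ and $y=c+F'$, and suppose that $d(x,y)\le2k$. Then
\[
|\Lambda(F)\,\triangle\,\Lambda(F')|\le d(x,y).
\]
If $\Lambda(F)=\Lambda(F')$, then $x=y$.
\end{proposition}
\begin{proof}
Pair $f\in F$ with $f'\in F'$ if the gap between their positions is less than $D/4$. Each operation has at most one partner. So the operations fall into groups of size one or two. Operations in different groups have gap at least $D/4$, and in particular the groups do not interleave.

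Let the \emph{block} of a group be the substring of $c$ from its first position to its last position. By~\eqref{eq:windows}, the substring between two consecutive blocks contains at least $D/4-L=(4k-1)L$ aperiodic windows. Hence it contains at least $4k-1\ge2k+1$ disjoint ones.

If operations at positions $i<j$ of $c$ give the same string, then $c[i..j-1]$ is constant. Therefore operations in different groups give different strings.

Let $a$ and $b$ be what the block of a group becomes in $x$ and in $y$. Their lengths differ by at most $2$. Call the group \emph{effective} if $a\ne b$. A group with one operation is effective, and $d(a,b)=1$. A group $\{f,f'\}$ is effective exactly when $c+\{f\}\ne c+\{f'\}$. In that case $d(a,b)\ge2$, because $|a|$ and $|b|$ have the same parity.

It follows that $|\Lambda(F)\triangle\Lambda(F')|$ is the number of operations in effective groups, and that this number is at most the sum of $d(a,b)$ over these groups. Merge the other blocks into the separators and apply Proposition~\ref{prop:add}. This gives the inequality. If $\Lambda(F)=\Lambda(F')$, then no group is effective, so $x=y$.
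\end{proof}

\subsection{Proof of Lemma~\ref{lem:keys}}
(a) Suppose that two patterns $E$ and $E'$ of $x$ have the same center. Apply Proposition~\ref{prop:labels} to the sets $E$ and $E'$ of operations on $x$. The two results are at distance $0$, so $\Lambda(E)=\Lambda(E')$. Distinct edits give distinct strings, so $E=E'$.

(b) Suppose that $\kappa(x,E)=\kappa(y,E')$, and let $c$ be the common center. If $i<j$ are consecutive positions of edits in $E$, then $x[i+1..j-1]$ survives in $c$. By~\eqref{eq:windows} it contains at least $D-L$ aperiodic windows. In $c$, these windows end strictly between the positions of the two corresponding operations of $E^{-1}$. Hence the positions of $E^{-1}$ have pairwise gaps at least $D-L\ge D/2$ in $c$. The same holds for $E'^{-1}$.

Since $x\ne y$ and $d(x,y)\le2k$, Proposition~\ref{prop:labels} shows that $\Lambda(E^{-1})\triangle\Lambda(E'^{-1})$ has between $1$ and $2k$ elements. The keys are equal and the field has characteristic two, so the power sums with exponents $1,3,\dots,2k-1$ vanish on the image of this set under $\alpha_c$. This contradicts Lemma~\ref{lem:bch}.\hfill$\square$

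\section{Moving patterns between nearby strings}\label{sec:transfer}
Here we collect the properties of $\mu_x$ that the counting needs. All strings in this section have length at most $2n$. We say that an edit of $x$ is \emph{near} a position $g$ if the gap between its position and $g$ is less than $2D$.

\begin{proposition}\label{prop:hit}
The edits of $x$ have total weight at most $\lambda p(|x|+1)$, and those near a given position have total weight at most $Kp$. If $E$ is drawn from $\mu_x$, then:
\begin{enumerate}
\item[(a)] each edit $e$ belongs to $E$ with probability at most $w_x(e)$;
\item[(b)] for given positions $g_1,\dots,g_b$, the probability that $E$ contains distinct edits $e_1,\dots,e_b$ with each $e_h$ near $g_h$ is at most $(Kp)^b$.
\end{enumerate}
\end{proposition}
\begin{proof}
The positions with a given value of $\beta_x$ have depths $1,2,3,\dots$, and each carries at most two edits. These edits therefore have total weight at most $2p(1+\ln(2n+1))=\lambda p$. There are at most $|x|+1$ values of $\beta_x$, and fewer than $4D$ of them occur among edits near a given position. This proves the first sentence.

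Every subset of a pattern is a pattern. So for each set $S$ of edits, the patterns that contain $S$ have total weight at most $w_x(S)Z(x)$. That is, $\Pr[S\subseteq E]\le w_x(S)$. This gives (a), and a union bound over $(e_1,\dots,e_b)$ gives (b).
\end{proof}

Fix an alignment of strings $v$ and $y$ whose skips start at $(l_1,j_1),\dots,(l_t,j_t)$. A position $j$ of $y$ is \emph{remote} if $\Delta_y(j,j_s)\ge2D$ for all $s$. For $j\notin\{j_1,\dots,j_t\}$, the alignment passes through exactly one pair $(\varphi(j),j)$. We let $\varphi$ also send an operation on $y$ at $j$ to the same operation on $v$ at $\varphi(j)$.

\begin{proposition}\label{prop:transfer}
Let $j$ and $j'$ be remote positions of $y$.
\begin{enumerate}
\item[(a)] The map $\varphi$ sends each edit of $y$ at $j$ to an edit of $v$ of the same weight.
\item[(b)] We have $\Delta_v(\varphi(j),l_s)\ge D$ for every $s$.
\item[(c)] If no $j_s$ lies between $j$ and $j'$, then $\Delta_v(\varphi(j),\varphi(j'))=\Delta_y(j,j')$.
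\end{enumerate}
Consequently, $\varphi$ maps the patterns of $y$ that use only remote positions injectively to patterns of $v$, and it preserves their weights.
\end{proposition}
\begin{proof}
Let $s$ be the number of skips with $j_s<j$. Let $J$ be the interval of positions $b$ of $y$ with $j_s+L\le b<j_{s+1}$. Here the first condition is dropped if $s=0$, and the second is dropped if $s=t$.

We claim that $b\in J$ is a break of $y$ if and only if $\varphi(b)$ is a break of $v$. If $b=|y|+1$, then $\varphi(b)=|v|+1$, and both are breaks. If $b\le|y|$ and $s=0$, then $\varphi(b)=b$ and the two strings agree up to position $b$. In the remaining case, the window that ends at $b$ lies in the common stretch $u_s$. The claim follows.

Suppose that $s>0$. The interval $(j_s,j]$ contains at least $2D$ breaks, and all but at most $L$ of them lie in $J$. Hence $\Delta_v(l_s,\varphi(j))\ge2D-L\ge D$. Also, both $j$ and the last break in $[1,j]$ lie in $J$. This last statement is also true when $s=0$, so in all cases $\rho_v(\varphi(j))=\rho_y(j)$.

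Suppose that $s<t$. The interval $(j,j_{s+1})$ contains at least $2D-1$ breaks, all in $J$. Hence $\Delta_v(\varphi(j),l_{s+1})\ge D$, and the letters $y_j$ and $y_{j+1}$ lie in $u_s$. If instead $s=t$, then $y$ from position $j$ on equals $v$ from position $\varphi(j)$ on.

Whether an operation at $j$ is an edit depends only on the letters at $j$ and $j+1$, or on their absence. This proves (a). Part (b) holds for the skips adjacent to $j$, and so for all skips. In (c), both positions lie in $J$, and the claim applies.

Finally, $\varphi$ is injective. Two edits of a pattern keep their gap by (c) if no skip lies between them, and otherwise their images have gap at least $2D$ by (b).
\end{proof}

\begin{proposition}\label{prop:Z}
If $d(v,y)\le2k$, then $Z(y)\le3Z(v)$.
\end{proposition}
\begin{proof}
Fix an alignment with at most $2k$ skips, and let $N$ be the set of edits of $y$ at positions that are not remote. By Proposition~\ref{prop:hit} and~\eqref{eq:assume}, these edits have total weight at most $2kKp\le1$. Every pattern of $y$ is the union of a subset of $N$ and a pattern that uses only remote positions. Proposition~\ref{prop:transfer} now gives
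\[
Z(y)\le Z(v)\prod_{e\in N}\big(1+w_y(e)\big)\le3Z(v).\qedhere
\]
\end{proof}

\section{Counting conflicts}\label{sec:count}
This section proves Lemma~\ref{lem:types}. We first describe the differences between two confusable strings and define the types. We then bound the left sides of~\eqref{eq:strings} and~\eqref{eq:keys} for each type, and finally compare the bounds for a conflict and its reverse.

For each unordered pair of confusable strings $x,y$, fix an alignment with $t=d(x,y)\le2k$ skips that makes a match whenever the two current letters are equal. One exists because $d(au,av)=d(u,v)$. Let skip $s$ start at $(i_s,j_s)$, so that it lies between the stretches $u_{s-1}$ and $u_s$. Then
\begin{equation}\label{eq:greedy}
x_{i_s}\ne y_{j_s}\quad\text{or}\quad i_s=n+1\quad\text{or}\quad j_s=n+1 .
\end{equation}

Skips $s$ and $s+1$ are \emph{linked} if $u_s$ contains fewer than $6D$ aperiodic windows. By~\eqref{eq:windows}, linked skips have gap at most $7D$, and consecutive skips that are not linked have gap at least $6D$. Both statements hold in $x$ and in $y$. A \emph{cluster} is a maximal chain of at least two linked skips. A skip that is in no cluster is \emph{lone}. Skip $s$ is \emph{short} if $s>1$ and $|u_{s-1}|<L-1$. A short skip is linked to the preceding skip.

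\begin{proposition}\label{prop:anchor}
\leavevmode
\begin{enumerate}
\item[(a)] If skip $s$ is not short, then $i_s$ is a break of $x$ or $j_s$ is a break of $y$.
\item[(b)] A lone skip, viewed as an operation on $x$, is an edit.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) We use the periodicity argument of Fine and Wilf~\cite{fw}. Suppose that neither position is a break. Then $L\le i_s,j_s\le n$. The skip is preceded by at least $L-1$ matched letters: for $s>1$ because it is not short, and for $s=1$ because $i_1=j_1\ge L$. Let $W$ be the last $L-1$ of these letters.

The windows $Wx_{i_s}$ and $Wy_{j_s}$ have periods $a\le P$ and $b\le P$, respectively. The string $W$ has both periods, and $L-a-b\ge1$. Hence
\[
x_{i_s}=W_{L-a}=W_{L-a-b}=W_{L-b}=y_{j_s},
\]
which contradicts~\eqref{eq:greedy}.

(b) An insertion is an edit by~\eqref{eq:greedy}. Suppose that the skip deletes $x_{i_s}$. Since it is lone, it is either the last step of the alignment or is followed by a match. In the first case $i_s=n$. In the second case $x_{i_s+1}=y_{j_s}\ne x_{i_s}$.
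\end{proof}

The \emph{type} of a conflict $(x,E,y,E')$ consists of the following data.
\begin{itemize}
\item The number $t$ of skips, and which of them are linked.
\item For each skip $s$: whether it is short, whether $i_s$ is a break of $x$, and whether $j_s$ is a break of $y$.
\item For each cluster: the largest power of two $G$ that is at most one plus the total length of the stretches between its skips. At most $n-1$ letters of $x$ are matched, so $G\le n$.
\item For each lone skip $s$: the largest powers of two $R\le\rho_x(i_s)$ and $R'\le\rho_y(j_s)$.
\item For each lone skip $s$: two bits $\varepsilon$ and $\varepsilon'$. Here $\varepsilon=1$ if $E$ has an edit near $i_s$, and $\varepsilon'=1$ if $E'$ has an edit near $j_s$.
\end{itemize}
There are $M^{O(k)}$ types. The type $\tau$ of a conflict determines the type $\bar\tau$ of its reverse.

For a cluster of $\sigma$ skips, let $a$ be the number of its skips that are neither short nor at a break of $x$. Define $a'$ in the same way for $y$. Proposition~\ref{prop:anchor}(a) gives
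\begin{equation}\label{eq:aa}
a+a'\le\sigma .
\end{equation}

The \emph{record} of skip $s$ is its position $i_s$ together with its operation on $x$, for which there are three possibilities. The string $x$ and the list of all records determine $y$.

\begin{proposition}\label{prop:records}
Fix $x$ and a type $\tau$, and let $(x,E,y,E')$ range over the conflicts of type $\tau$.
\begin{enumerate}
\item[(a)] The list of records of a given cluster takes at most $M^{O(\sigma)}\,nG^{a-1}$ values.
\item[(b)] The record of a given lone skip takes at most $12n/R'$ values.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The interval of positions of $x$ from the first to the last skip of the cluster has at least $G$ and at most $2G+2k$ elements. So it contains a multiple $g$ of $G$, for which there are at most $(n+1)/G$ choices. Every skip of the cluster has gap at most $7D\sigma\le14kD$ from $g$.

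Given $g$, choose the positions of the skips in order. A short skip has at most $L$ possible positions once the preceding one is known. A skip at a break of $x$ has at most $28kD+1$ possible positions. Each of the $a$ other skips has at most $4G+4k+1\le9kG$. Multiplying these numbers, and including $3^\sigma$ for the operations, gives the bound.

(b) This is clear if $R'=1$, so let $R'\ge2$. Then $j_s$ is not a break of $y$. A lone skip is not short, so $i_s$ is a break of $x$ by Proposition~\ref{prop:anchor}(a).

The $R'-2$ positions just before $j_s$ are not breaks of $y$. We claim that the $R'-2$ positions just before $i_s$ are not breaks of $x$. If $s=1$, this holds because $x$ and $y$ agree before the skip. If $s>1$, then $u_{s-1}$ contains an aperiodic window. That window ends at a break of $y$, hence before the positions in question. The windows that end at those positions therefore lie in the common stretch $u_{s-1}$, and the claim follows.

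At most $(n+1)/(R'-1)\le4n/R'$ breaks of $x$ are immediately preceded by $R'-2$ positions that are not breaks. There are three possible operations.
\end{proof}

For a type $\tau$, let $X(\tau)$ be the product of $nG^{a-1}$ over its clusters. Define
\begin{align*}
U(\tau)&=X(\tau)\prod_{\text{lone skips}}\frac{n}{R'}\,p^{\varepsilon+\varepsilon'},\\
V(\tau)&=n^k\,X(\tau)\prod_{\substack{\text{lone skips}\\ \varepsilon'=1}}np\ \prod_{\substack{\text{lone skips}\\ \varepsilon'=0}}\frac{R}{p}.
\end{align*}

\begin{proposition}\label{prop:U}
For every $x$ and every type $\tau$, the left side of~\eqref{eq:strings} is at most $M^{O(k)}U(\tau)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:records}, at most $M^{O(k)}X(\tau)\prod_{\text{lone}}(n/R')$ strings $y$ occur. Fix one of them. Let $b$ and $b'$ be the numbers of lone skips with $\varepsilon=1$ and with $\varepsilon'=1$.

Distinct lone skips have gap at least $6D$, so no edit is near two of them. By Proposition~\ref{prop:hit}(b), the patterns $E$ allowed by $\tau$ have total probability at most $(Kp)^b$. Likewise, the patterns $E'$ allowed by $\tau$ have total probability at most $(Kp)^{b'}$. Multiplying the three bounds proves the claim.
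\end{proof}

The next proposition contains the saving over the greedy bound. A lone skip with $\varepsilon'=0$ is merged into the pattern, and its position never has to be named.

\begin{proposition}\label{prop:V}
For every $x$ and every type $\tau$, the left side of~\eqref{eq:keys} is at most $M^{O(k)}V(\tau)$.
\end{proposition}
\begin{proof}
Call a skip \emph{absorbed} if it is lone and has $\varepsilon'=0$, and call it \emph{named} otherwise. Let $b'$ be the number of named lone skips. Put
\[
Y=\prod_{\text{absorbed skips}}\frac{2R}{p}.
\]
Consider a conflict $(x,E,y,E')$ of type $\tau$. Let $S$ be the list of records of its named skips, and let $v$ be the string obtained from $x$ by carrying out only these skips. Then $v$ is determined by $x$ and $S$, and $|v|\le2n$.

\emph{Step 1: the center of $(y,E')$ is a center of $v$.}
By Proposition~\ref{prop:anchor}(b), the absorbed skips are edits of $x$. Each has gap at least $6D$ from every other skip. So they form a pattern of $x$ whose positions are remote for the alignment of $v$ and $x$ given by the named skips. By Proposition~\ref{prop:transfer}, its image $F$ is a pattern of $v$ with
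\[
w_v(F)=\prod_{s\text{ absorbed}}\frac{p}{\rho_x(i_s)}\ge\frac1Y .
\]
Moreover, $v+F=y$.

Now consider the alignment of $v$ and $y$ whose skips are the edits of $F$, and let $\varphi$ be its map on positions. In $y$, its skips are at the positions $j_s$ of the absorbed skips. Since these have $\varepsilon'=0$, every edit of $E'$ is at a remote position. By Proposition~\ref{prop:transfer}, $\varphi(E')$ is a pattern of $v$ of weight $w_y(E')$, and its edits have gap at least $D$ from those of $F$. Hence $\hat E=\varphi(E')\cup F$ is a pattern of $v$, and
\[
v+\hat E=y+E',\qquad w_y(E')\le Y\,w_v(\hat E).
\]
Proposition~\ref{prop:Z}, with the roles of the strings exchanged, gives $Z(v)\le3Z(y)$. Therefore
\begin{equation}\label{eq:compare}
\mu_y(E')\le3Y\mu_v(\hat E).
\end{equation}

\emph{Step 2: $\hat E$ has edits near $b'$ positions determined by $S$.}
Let $s$ be a named lone skip, and let $e\in E'$ be an edit near $j_s$. The position $j_s$ has gap at least $6D$ from every absorbed skip. So it is remote, and no absorbed skip lies between it and $e$. By Proposition~\ref{prop:transfer}(c), the edit $\varphi(e)\in\hat E$ is near $\varphi(j_s)$. Different named lone skips give different edits $e$.

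The position $\varphi(j_s)$ equals $i_s$ plus the net change in length caused by the named skips before $s$. It is therefore determined by $S$. By Proposition~\ref{prop:hit}(b), for fixed $S$ the patterns $\hat E$ that can arise have total $\mu_v$-probability at most $(Kp)^{b'}$.

\emph{Step 3: summing over centers.}
For each string $c$ that is the center of $(y,E')$ in some conflict $(x,E,y,E')$ of type $\tau$, choose such a conflict with $\mu_y(E')$ as large as possible. Call this value $m(c)$. The associated pair $(S,\hat E)$ determines $c=v+\hat E$, so different centers give different pairs.

By Proposition~\ref{prop:records}, the list $S$ takes at most $M^{O(k)}X(\tau)\,n^{b'}$ values. Together with~\eqref{eq:compare} and Step 2, this gives
\[
\sum_c m(c)\le M^{O(k)}X(\tau)\,n^{b'}\cdot3Y\,(Kp)^{b'} .
\]
Each center occurs in at most $Q^k\le(16n)^k$ keys. Multiplying by this factor gives $M^{O(k)}V(\tau)$.
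\end{proof}

\begin{proposition}\label{prop:product}
For every type $\tau$ of a conflict, $U(\tau)V(\tau)U(\bar\tau)V(\bar\tau)\le n^{7k}$.
\end{proposition}
\begin{proof}
Passing from $\tau$ to $\bar\tau$ exchanges $a$ with $a'$, $R$ with $R'$, and $\varepsilon$ with $\varepsilon'$. The two factors $n^k$ contribute $n^{2k}$. There are at most $2k$ skips, so it suffices to show that the rest of the product is at most $n^{5/2}$ per skip.

Consider a cluster of $\sigma\ge2$ skips. By~\eqref{eq:aa} and $G\le n$, it contributes
\[
\big(n^2G^{a+a'-2}\big)^2\le\big(n^2G^{\sigma-2}\big)^2\le n^{2\sigma}.
\]

A lone skip contributes $n^2p^{2(\varepsilon+\varepsilon')}/(RR')$ to $U(\tau)U(\bar\tau)$. Recall that $p=n^{-1/4}$. Including its factors in $V(\tau)$ and $V(\bar\tau)$, we get
\begin{align*}
(\varepsilon,\varepsilon')=(0,0):&\qquad \frac{n^2}{RR'}\cdot\frac Rp\cdot\frac{R'}p=\frac{n^2}{p^2}=n^{5/2},\\
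(\varepsilon,\varepsilon')=(0,1):&\qquad \frac{n^2p^2}{RR'}\cdot np\cdot\frac{R'}p\le n^3p^2=n^{5/2},\\
(\varepsilon,\varepsilon')=(1,1):&\qquad \frac{n^2p^4}{RR'}\cdot np\cdot np\le n^4p^6=n^{5/2}.
\end{align*}
The case $(1,0)$ is symmetric to $(0,1)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:types}}
Call $\tau$ cheap if $\min\{U(\tau),V(\tau)\}\le n^{7k/4}$. By Proposition~\ref{prop:product}, one of the four numbers $U(\tau)$, $V(\tau)$, $U(\bar\tau)$, $V(\bar\tau)$ is at most $n^{7k/4}$. So $\tau$ or $\bar\tau$ is cheap, which is (a). Part (b) follows from Propositions~\ref{prop:U} and~\ref{prop:V}.\hfill$\square$

\section{The random code}\label{sec:random}
We now prove Lemma~\ref{lem:random}. Let $A\ge1$ be the number of types multiplied by the common right side of~\eqref{eq:strings} and~\eqref{eq:keys}. Then $A=M^{O(k)}n^{7k/4}$. Put $\theta=1/(4A)$. The code is produced as follows.
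\begin{enumerate}
\item \textbf{Step 1:} For each key $\kappa$, draw $\xi_\kappa$ uniformly from $[0,1]$, independently of the other keys.
\item \textbf{Step 2:} For $x\in\{0,1\}^n$ and a pattern $E$ of $x$, call $(x,E)$ \emph{active} if $|E|\le r$ and $\xi_{\kappa(x,E)}\le\theta\mu_x(E)$.
\item \textbf{Step 3:} Call $(x,E)$ \emph{blocked} if there is a conflict $(x,E,y,E')$ of cheap type in which $(y,E')$ is active.
\item \textbf{Step 4:} Let $\cC$ be the set of all $x$ for which some $(x,E)$ is active and not blocked.
\end{enumerate}

The set $\cC$ is a $k$-deletion code. Indeed, suppose that $x$ and $y$ are confusable and that $(x,E)$ and $(y,E')$ are both active. By Lemma~\ref{lem:types}(a), at least one of the two pairs is blocked.

The event $x\in\cC$ involves only keys $\kappa(y,E')$ with $d(x,y)\le2k$ and $|E'|\le r$. Their centers are within distance $r+2k$ of $x$, as required.

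It remains to bound $\Pr[x\in\cC]$ from below. By Proposition~\ref{prop:hit}, a pattern drawn from $\mu_x$ has expected size at most $\lambda p(n+1)\le r/4$. By Markov's inequality, the patterns with $|E|\le r$ have total probability at least $3/4$. So the probabilities of the events ``$(x,E)$ is active'' add up to a number between $3\theta/4$ and $\theta$. These events are independent by Lemma~\ref{lem:keys}(a). Hence
\begin{equation}\label{eq:active}
\Pr[\text{some }(x,E)\text{ is active}]\ge\frac{3\theta}4-\frac{\theta^2}2 .
\end{equation}

Next fix a cheap type $\tau$. Let $q_\tau(E)$ be the probability that there is a conflict $(x,E,y,E')$ of type $\tau$ in which $(y,E')$ is active. We bound $\sum_E\mu_x(E)q_\tau(E)$ in two ways.
\begin{itemize}
\item A union bound over the pairs $(y,E')$ shows that the sum is at most $\theta$ times the left side of~\eqref{eq:strings}.
\item Among pairs $(y,E')$ with a common key $\kappa$, one can be active only if $\xi_\kappa$ is at most $\theta$ times the largest of their values $\mu_y(E')$. A union bound over keys shows that each $q_\tau(E)$, and hence the sum, is at most $\theta$ times the left side of~\eqref{eq:keys}.
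\end{itemize}
Apply Lemma~\ref{lem:types}(b) and add over the cheap types. This gives
\[
\sum_E\mu_x(E)\Pr[(x,E)\text{ is blocked}]\le\theta A=\frac14 .
\]

By Lemma~\ref{lem:keys}(b), the event that $(x,E)$ is blocked does not depend on $\xi_{\kappa(x,E)}$. It is therefore independent of the event that $(x,E)$ is active, and
\begin{equation}\label{eq:blocked}
\Pr[\text{some }(x,E)\text{ is both active and blocked}]\le\frac\theta4 .
\end{equation}
Since $\theta\le1/4$, inequalities~\eqref{eq:active} and~\eqref{eq:blocked} give
\[
\Pr[x\in\cC]\ge\frac\theta2-\frac{\theta^2}2\ge\frac\theta3 .
\]
Lemma~\ref{lem:random} follows with $\delta=\theta/3$.\hfill$\square$

\section{Encoding}\label{sec:encoding}
In this section we prove both theorems. We first find a partition of $\{0,1\}^n$ into few codes, and then use it to define the hash and the systematic encoder.

Suppose that~\eqref{eq:assume} fails. Then $n^{1/4}<2kK=M^{O(1)}$, so $2n^{2k}=M^{O(k)}$. By Lemma~\ref{lem:greedy}, $\{0,1\}^n$ has a partition into $M^{O(k)}$ $k$-deletion codes. One of them contains an $M^{-O(k)}$ fraction of $\cS$, which proves Theorem~\ref{thm:subset} in this case.

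Suppose now that~\eqref{eq:assume} holds, and let $\cC$ be the random code of Lemma~\ref{lem:random}. The expected size of $\cC\cap\cS$ is at least $\delta|\cS|$. This completes the proof of Theorem~\ref{thm:subset}.

To cover all strings we repeat the random choice, in the usual way of passing from a fractional cover to an integral one~\cite{lov}. Let $m=r+2k$, and take independent copies $\cC_1,\dots,\cC_J$ of $\cC$, where
\[
J=\big\lceil\delta^{-1}\ln(2\mathrm{e}\,n^{2m})\big\rceil .
\]
The event that a given $x$ lies in none of the copies has probability at most $\mathrm{e}^{-\delta J}\le1/(2\mathrm{e}\,n^{2m})$. It depends only on keys whose centers are within distance $m$ of $x$. So it is mutually independent of the corresponding events for all $y$ with $d(x,y)>2m$. By Lemmas~\ref{lem:greedy} and~\ref{lem:lll}, there is an outcome in which $\cC_1,\dots,\cC_J$ cover $\{0,1\}^n$. Since $m\le n^{3/4}M^{O(1)}$, we have $J\le n^{(7k+3)/4}M^{O(k)}$.

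In either case, $\{0,1\}^n$ is a union of at most $n^{(7k+3)/4}M^{O(k)}$ $k$-deletion codes. Let $\Hash(x)$ be the index of the first one that contains $x$, written with
\[
\ell\le\frac{7k+3}4\log n+O(k\log M)
\]
bits. Any two distinct strings of length $n$ within distance $k$ of the same string $z$ are confusable, so they have different hashes. Hence $z$ and $\Hash(x)$ determine $x$.

Finally, we protect the hash. By Lemma~\ref{lem:greedy}, there is an injective map $\mathrm{Enc}$ from $\{0,1\}^\ell$ into a $k$-deletion code of length $\ell'=\ell+\lceil16k\log(\ell+k)\rceil$. Since $\ell=O(k\log n)$, we have $\ell'=\ell+O(k\log M)$. The systematic encoder is
\[
\mathcal E(x)=\big(x,\ \mathrm{Enc}(\Hash(x))\big).
\]
Consider any subsequence of $\mathcal E(x)$ of length $n+\ell'-k$. Its last $\ell'-k$ letters form a subsequence of $\mathrm{Enc}(\Hash(x))$, so they determine $\Hash(x)$. Its first $n-k$ letters form a subsequence of $x$, and together with $\Hash(x)$ they determine $x$. The redundancy is $\ell'$, and Theorem~\ref{thm:main} is proved.\hfill$\square$

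\section{Conclusion and Future Work}\label{sec:conclusion}
We have shown that the greedy bound for systematic deletion codes and for deterministic document exchange can be improved by a constant factor, for every message. For fixed $k$, the optimal coefficient of $\log n$ now lies between $k$ and $(7k+3)/4$, and determining it remains open. It is also open whether a constant-factor gain is possible with polynomial-time encoding and decoding; our scheme searches among superpolynomially many centers. Finally, we count a substitution as one deletion and one insertion. The parity argument in Proposition~\ref{prop:labels} fails when a substitution counts as a single error, and we do not know whether Theorem~\ref{thm:main} holds in that model.

\end{document}
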